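\documentclass{article}
\begin{document}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\bc{\vskip3mm\begin{center}}
\def\ec{\end{center}\vskip3mm}

\title{Multiple eigenvalues on surfaces in terms of Dirac potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\bc
{\bf \S 1. Introduction}
\ec

This article deals with the multiplicities of eigenvalues on a closed
connected oriented surface of genus $g$ with an arbitrary smooth Riemannian
metric. We prove that the multiplicity of the $k$-th eigenvalue of the Dirac
operator is bounded in terms of $k$ and $g$ alone. The same argument halves
the coefficient of $g$ in the classical bound for the higher eigenvalues of
the Laplacian.

We work throughout with the operator
\be
{\cal D} =
\left(
\begin{array}{cc}
\partial & -U_1 \\
U_2 & \bar\partial
\end{array}
\right).
\label{1.1}
\ee
For $U_1=U_2=U$ its zero modes give surfaces in ${\bf R}^3$ by the
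Weierstrass representation, and $4U^2$ is the density of the Willmore
functional. In \cite{T} Taimanov studies surfaces by fixing the conformal
structure, recording the rest of the geometry in $U$, and then transforming
and deforming $U$ while preserving the Willmore functional. A similar
pattern appears in spectral problems. An eigenfunction is a zero mode of (\ref{1.1}),
and a meromorphic function transforms it into a zero mode for potentials
with the same absolute values.

Let $m_k$ be the multiplicity of the $k$-th positive eigenvalue of the
Laplacian, the eigenvalues being repeated according to multiplicity.
Cheng (\cite{Ch}) discovered that $m_k$ is bounded in terms of $k$ and $g$.
Besson (\cite{B}) obtained $m_k\leq 2k+4g+1$, and Nadirashvili (\cite{N})
lowered this to $2k+4$ for tori and to
\be
m_k \leq 2k+4g-1 \ \ \mbox{for} \ \ g\geq 2.
\label{1.2}
\ee
On the sphere $m_k\leq 2k-1$ for $k\geq 2$ (\cite{HHN}).
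S\'evennec (\cite{S}) proved that
\be
m_1 \leq 2g+3 \ \ \mbox{for} \ \ g\geq 2,
\label{1.3}
\ee
using the fact that a first eigenfunction has exactly two nodal domains.
For $k\geq 2$ we know of no general improvement of (\ref{1.2}).
The sublinear bounds of \cite{LM} require control of the curvature and of
the injectivity radius.

The proofs of these general bounds rest on Courant's nodal theorem.
An eigenspinor has isolated zeros and no nodal domains, and, as far as we
know, it has remained open whether Cheng's theorem holds for the Dirac
operator. The quaternionic Pl\"ucker formula (\cite{FLPP}) bounds the
multiplicity of an eigenvalue $\Lambda$ in terms of
$\Lambda^2\cdot\mbox{Area}$, but this quantity is unbounded in every
conformal class, already for the first eigenvalue (\cite{AJ}).
For magnetic Schr\"odinger operators, to which Courant's theorem does not
apply either, no topological bound exists (see \cite{E}).

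We prove one inequality for the $\bar\partial$-Laplacian of an arbitrary
line bundle (Theorem 1) and sharpen it by deforming the potentials
(Theorem 2). For the Dirac operator this settles the question above:
the quaternionic multiplicity of the $k$-th positive eigenvalue is at most
$2k+g$ (Theorem 4). We also bound the number of zeros of an eigenspinor and
find the largest multiplicity of the first eigenvalue for every spin
structure on the sphere and on the torus. For the Laplacian we obtain
\be
m_k \leq 2k+2g+1 \ \ \mbox{for} \ \ g\geq 2 \ \ \mbox{and all} \ \ k\geq 1
\label{1.4}
\ee
(Theorem 3). This improves (\ref{1.2}) and extends (\ref{1.3}) to all
eigenvalues. In conformal classes of small gonality the bound is lower
still. For instance, every metric on a hyperelliptic Riemann surface
satisfies $m_1\leq g+5$.

Several ingredients are borrowed. Imposing zeros on an eigenfunction by
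counting dimensions goes back to \cite{Ch}. Multiplying zero modes by
holomorphic functions is the argument of Aharonov and Casher (\cite{AC}).
Meromorphic functions of small degree were used to estimate the size of
eigenvalues by Yang and Yau (\cite{YY}). Topological obstructions over
spaces of parameters appear, in other forms, in \cite{N} and \cite{S}.

In \S 6 we explain what the method does not give and pose two problems.

\bc
{\bf \S 2. Representation of eigenfunctions via a Dirac operator}
\ec

Let $X$ be a compact connected Riemann surface of genus $g$ with canonical
bundle $K$ and a smooth conformal metric $e^{2\alpha}|dz|^2$, $z=x+iy$.
Let $L$ be a holomorphic line bundle on $X$ with a smooth Hermitian metric,
and let $e^{2\beta}$ be the squared norm of a local holomorphic frame.

We write $A$ for the operator $\bar\partial$ from sections of $L$ to
sections of $L\otimes\bar K$. In the local frames the $L^2$-norms of a
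section $u$ and of a form $v\,d\bar z$ are
$$
\|u\|^2=\int |u|^2e^{2\alpha+2\beta}dx\,dy, \qquad
\|v\|^2=2\int |v|^2e^{2\beta}dx\,dy,
$$
and therefore
\be
Au=\bar\partial u, \qquad
A^*v=-2e^{-2\alpha-2\beta}\,\partial(e^{2\beta}v).
\label{2.1}
\ee
For any function $f$ this gives
\be
A(fu)=fAu+f_{\bar z}\,u, \qquad
A^*(fv)=fA^*v-2e^{-2\alpha}f_z\,v.
\label{2.2}
\ee
Thus $A$ commutes with holomorphic factors and $A^*$ with antiholomorphic
ones.

The kernels of $A$ and $A^*$ have dimensions
$$
h^0=\dim H^0(X,L), \qquad h^1=\dim H^1(X,L),
$$
and $A^*A$ and $AA^*$ have the same positive eigenvalues with the same
multiplicities.

Fix an eigenvalue $\lambda^2$ of $A^*A$, with $\lambda>0$. Let $m$ be its
complex multiplicity, and let $n$ be the number of eigenvalues in
$(0,\lambda^2)$, counted with multiplicity. Denote by $E$ the space of
pairs $(u,v)$ such that
\be
Au=\lambda v, \qquad A^*v=\lambda u.
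\label{2.3}
\ee
The map $(u,v)\mapsto u$ identifies $E$ with the eigenspace, so $\dim E=m$.
Substituting (\ref{2.1}) into (\ref{2.3}) we get

{\bf Proposition 1.}
{\sl A pair $(u,v)$ belongs to $E$ if and only if, in the local frames,
$\psi=(-\sqrt2\,e^{2\beta}v,\,u)$ is a zero mode of (\ref{1.1}) with}
\be
U_1=\frac{\lambda}{\sqrt2}\,e^{2\alpha+2\beta}, \qquad
U_2=\frac{\lambda}{\sqrt2}\,e^{-2\beta}.
\label{2.4}
\ee

Let $F_0$ and $F_1$ be the sums of the eigenspaces of $A^*A$ and of $AA^*$,
respectively, with eigenvalues in $[0,\lambda^2)$. Then
\be
\dim F_0=h^0+n, \qquad \dim F_1=h^1+n.
\label{2.5}
\ee
By the spectral theorem, for sections of the Sobolev class $W^{1,2}$ we have
\be
\|A\varphi\|\geq\lambda\|\varphi\| \ \ \mbox{if} \ \ \varphi\perp F_0,
\qquad
\|A^*\chi\|\geq\lambda\|\chi\| \ \ \mbox{if} \ \ \chi\perp F_1.
\label{2.6}
\ee
Equality in the first inequality implies $A^*A\varphi=\lambda^2\varphi$.

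{\bf Examples.}

1) The trivial bundle with $\beta=0$. Here $2A^*A$ is the Laplacian on
complex functions, $h^0=1$, and $h^1=g$.

2) A spin structure, that is, a bundle $L$ with $L^2=K$ and
$2\beta=-\alpha$. The Dirac operator of the metric is $\sqrt2\,(A+A^*)$
(\cite{H}), and $E$ is its eigenspace with eigenvalue
$\Lambda=\sqrt2\,\lambda$. The two potentials coincide:
$$
U_1=U_2=U=\frac{\Lambda}{2}\,e^{\alpha}.
$$
So (\ref{1.1}) is the operator of \cite{T}. A nonzero solution $\psi$
defines a branched immersion of the universal covering of $X$ into
${\bf R}^3$, with metric $|\psi|^4|dz|^2$ and mean curvature $2U/|\psi|^2$.
Its branch points are the zeros of $\psi$.

3) A spin structure tensored with a Hermitian line bundle of degree $p$
carrying a unitary connection. The $(0,1)$-part of the connection makes the
product holomorphic. Then $\sqrt2\,(A+A^*)$ is the Dirac operator in a
magnetic field of flux $2\pi p$, its square is the Pauli operator, and
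$h^0-h^1=p$.

\bc
{\bf \S 3. Meromorphic functions and induced transformations of potentials}
\ec

Let $f$ be a nonzero meromorphic function on $X$. Away from its zeros and
poles, the substitution
$$
(\psi_1,\psi_2)\rightarrow(\bar f\psi_1,\,f\psi_2)
$$
takes zero modes of (\ref{1.1}) to zero modes of the operator with
potentials
\be
\tilde U_1=\frac{\bar f}{f}\,U_1, \qquad \tilde U_2=\frac{f}{\bar f}\,U_2.
\label{3.1}
\ee
Only the phases of the potentials change. Consequently the two components
of the new solution cannot both have Rayleigh quotients above $\lambda^2$.
The following statement, which is based on this, replaces Courant's theorem.

{\bf Proposition 2.}
{\sl Let $(u,v)\in E$ and let $f$ be a nonconstant meromorphic function.
Suppose that $fu$ and $\bar fv$ are of class $W^{1,2}$ and that
\be
fu\perp F_0, \qquad \bar fv\perp F_1.
\label{3.2}
\ee
Then $u=0$ and $v=0$.}

Proof of Proposition 2.

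By (\ref{2.2}) and (\ref{2.3}), outside the poles of $f$ we have
$$
A(fu)=\lambda fv, \qquad A^*(\bar fv)=\lambda\bar fu.
$$
Since $|\bar f|=|f|$, it follows that
$$
\|A(fu)\|^2-\lambda^2\|fu\|^2=\lambda^2\left(\|fv\|^2-\|fu\|^2\right),
$$
$$
\|A^*(\bar fv)\|^2-\lambda^2\|\bar fv\|^2=
\lambda^2\left(\|fu\|^2-\|fv\|^2\right).
$$
The left-hand sides are nonnegative by (\ref{2.6}) and (\ref{3.2}), and the
right-hand sides add up to zero. Hence both vanish, and $fu$ is an
eigensection of $A^*A$ with eigenvalue $\lambda^2$. Using (\ref{2.2}) once
more we find, outside the poles,
$$
\lambda^2fu=A^*A(fu)=\lambda A^*(fv)=
\lambda^2fu-2\lambda e^{-2\alpha}f_z\,v.
$$
Thus $f_zv=0$. The differential of $f$ has finitely many zeros, so $v=0$,
and then $u=0$ by (\ref{2.3}). Proposition 2 is proved.

The regularity hypothesis is easy to satisfy.

{\bf Proposition 3.}
{\sl Let $(u,v)\in E$. If all poles of $f$ are simple and both $u$ and $v$
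vanish at each of them, then $fu$ and $\bar fv$ are of class $W^{1,2}$.}

Proof of Proposition 3.

Let $z=0$ be a pole. The sections $u$ and $v$ are smooth. Since
$u(0)=v(0)=0$, the equations (\ref{2.3}) and (\ref{2.1}) give
$u_{\bar z}(0)=0$ and $v_z(0)=0$. Hence
$$
u=c_1z+R_1, \qquad v=c_2\bar z+R_2,
$$
where $R_j=O(|z|^2)$ and $dR_j=O(|z|)$. Therefore $u/z$ and $v/\bar z$ are
Lipschitz near $0$. Proposition 3 is proved.

Let $\gamma$ be the gonality of $X$, that is, the least degree of a
nonconstant meromorphic function. We use the following case of the
Brill--Noether existence theorem (\cite{ACGH}, Chapter V).
Let $W^1_d$ be the projective variety of line bundles of degree $d$ with at
least two independent sections. If $d\leq g+1$ and $2d-g-2\geq 0$, then
$W^1_d$ is nonempty and
\be
\dim W^1_d\geq 2d-g-2.
\label{3.3}
\ee
In particular,
\be
\gamma\leq\left[\frac{g+3}{2}\right].
\label{3.4}
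\ee

{\bf Theorem 1.}
{\sl For every conformal metric on $X$ and every Hermitian holomorphic line
bundle $L$,}
\be
m\leq 2n+h^0+h^1+2\gamma.
\label{3.5}
\ee

Proof of Theorem 1.

Take a meromorphic function $f$ of degree $\gamma$. After composing it with
a M\"obius transformation we may assume that $\infty$ is a regular value,
so that $f$ has $\gamma$ simple poles.

The pairs $(u,v)\in E$ which vanish at all poles form a subspace $E'$ with
$\dim E'\geq m-2\gamma$. By Proposition 3, the orthogonal projections of
$fu$ to $F_0$ and of $\bar fv$ to $F_1$ define a complex linear map
$$
E'\rightarrow F_0\oplus F_1.
$$
By Proposition 2 it is injective, and (\ref{3.5}) follows from (\ref{2.5}).
Theorem 1 is proved.

If we fix the solution and vary $f$ instead, we obtain a bound on its zeros.

{\bf Proposition 4.}
{\sl For a nonzero pair $(u,v)\in E$, the sections $u$ and $v$ have at most
$2n+h^0+h^1+g$ common zeros.}

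Proof of Proposition 4.

Let $Z$ be a set of $r$ common zeros. By the Riemann--Roch theorem, the
functions with at most simple poles in $Z$ and no other poles form a space
of dimension at least $r+1-g$. The first condition in (\ref{3.2}) is linear
in $f$ and the second is antilinear. Together they define a complex
subspace of codimension at most $2n+h^0+h^1$. By Propositions 2 and 3 this
subspace contains only constants. Hence
$$
r+1-g-(2n+h^0+h^1)\leq 1,
$$
and Proposition 4 is proved.

\bc
{\bf \S 4. Deformations of potentials via families of pencils}
\ec

For even $g$ the inequality (\ref{3.4}) gives $2\gamma\leq g+2$, but for odd
$g$ it gives only $2\gamma\leq g+3$. When equality holds in the latter, the
pencils of degree $\gamma$ move in a compact family. By (\ref{3.1}) this
family deforms the potentials without changing their absolute values.
We use this deformation to gain the missing unit.

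{\bf Theorem 2.}
{\sl If $h^0\neq h^1$, then}
\be
m\leq 2n+h^0+h^1+g+2.
\label{4.1}
\ee

Proof of Theorem 2.

By Theorem 1 and (\ref{3.4}), we need only consider the case in which $g$
is odd and $\gamma=(g+3)/2$. We shall construct a vector bundle $G$ of rank
$2n+h^0+h^1+2\gamma$ over a compact curve, such that $G$ has nonzero degree
and $G^*$ contains a trivial subbundle of rank $m$.

1) {\it A family of pencils.}
By (\ref{3.3}), the variety $W^1_\gamma$ contains an irreducible projective
curve. Let $C$ be its normalisation. Pulling back a Poincar\'e bundle we get
a holomorphic line bundle ${\cal M}$ on $C\times X$. Denote by $M_t$ its
restriction to $\{t\}\times X$ and by ${\cal M}_x$ its restriction to
$C\times\{x\}$. Tensoring with a bundle on $C$ we arrange that
\be
\deg{\cal M}_x=0 \ \ \mbox{for all} \ \ x\in X.
\label{4.2}
\ee

Each $M_t$ has exactly two independent sections and no base points.
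Otherwise some $M_t(-x)$ would have two independent sections, whose ratio
would be a nonconstant function of degree less than $\gamma$.
So the spaces $V_t=H^0(X,M_t)$ form a holomorphic bundle $V$ of rank two on
$C$, and each $V_t$ defines a map $X\rightarrow{\bf C}P^1$ of degree
$\gamma$.

We claim that
\be
\deg V\neq 0.
\label{4.3}
\ee
For $x,x'\in X$ the determinant of the evaluations at $x$ and $x'$ is a
holomorphic section of
$$
(\det V)^{-1}\otimes{\cal M}_x\otimes{\cal M}_{x'}.
$$
It vanishes at $t$ exactly when $x$ and $x'$ lie in one fibre of the map
defined by $V_t$. If $\deg V=0$, then by (\ref{4.2}) this section vanishes
either everywhere or nowhere on $C$. Hence all our maps have the same fibres
as sets. A general fibre is a reduced divisor of $M_t$, so all $M_t$ are
isomorphic. This contradicts the choice of $C$ and proves (\ref{4.3}).

The real rank of $V$ is greater than the real dimension of $C$. Therefore
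$V$ has a smooth nowhere vanishing section $t\mapsto s_t\in V_t$. Choose a
smooth complementary line subbundle $Q$, so that
\be
V={\bf C}s\oplus Q, \qquad \deg Q=\deg V\neq 0.
\label{4.4}
\ee

2) {\it A family of Dirac operators.}
Let $\xi$ be a section of $L\otimes M_t^{-1}$ and let $\eta$ be a section of
$L\otimes\bar K\otimes\bar M_t^{-1}$, both of class $W^{1,2}$.
By (\ref{2.2}), the expressions $A\xi$ and $A^*\eta$ are well defined if we
use holomorphic frames of $M_t^{-1}$ and their conjugates. Put
\be
P_t(\xi,\eta)=
\left(A\xi-\lambda\,\frac{\bar s_t}{s_t}\,\eta,\ \
A^*\eta-\lambda\,\frac{s_t}{\bar s_t}\,\xi\right).
\label{4.5}
\ee
This is the operator (\ref{1.1}) after the transformation (\ref{3.1}) with
$1/s_t$ in place of $f$. If
\be
u=s_t\xi, \qquad v=\bar s_t\eta, \qquad (a,b)=P_t(\xi,\eta),
\label{4.6}
\ee
then
\be
s_ta=Au-\lambda v, \qquad \bar s_tb=A^*v-\lambda u.
\label{4.7}
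\ee

The coefficients $\bar s_t/s_t$ and $s_t/\bar s_t$ have modulus one.
In a local trivialisation of the family over $C$ they converge almost
everywhere as $t\rightarrow t_0$, and hence they converge in $L^4$.
The embedding $W^{1,2}\subset L^4$ is compact. So the zero order terms in
(\ref{4.5}) are compact operators $W^{1,2}\rightarrow L^2$ which depend on
$t$ continuously in norm. Thus $P_t$ is a continuous family of Fredholm
operators.

Let $\pi_0$ and $\pi_1$ be the orthogonal projections to $F_0$ and $F_1$.
Define
$$
R_t(\xi,\eta)\in\mbox{Hom}(Q_t,F_0)\oplus\mbox{Hom}(\bar Q_t,F_1)
$$
as the pair of maps $q\mapsto\pi_0(q\xi)$ and
$\bar q\mapsto\pi_1(\bar q\eta)$, and put $T_t=(P_t,R_t)$.

Every $T_t$ is injective. Indeed, suppose that $T_t(\xi,\eta)=0$.
By (\ref{4.7}), the pair $(u,v)$ from (\ref{4.6}) belongs to $E$.
Take a nonzero $q\in Q_t$. The function $f=q/s_t$ is nonconstant, and the
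sections
$$
fu=q\xi, \qquad \bar fv=\bar q\eta
$$
are of class $W^{1,2}$ and satisfy (\ref{3.2}). Proposition 2 gives $u=0$
and $v=0$, so $\xi=0$ and $\eta=0$.

It follows that the cokernels of $T_t$ form a complex vector bundle $G$ on
$C$, and that the index of the family $T$ in the $K$-theory of $C$ is $-[G]$.

3) {\it The rank and the degree of $G$.}
The index does not change if we contract the compact terms to zero.
For a holomorphic line bundle $N$ on $X$ denote by $I(N)$ the index of the
family of operators $\bar\partial$ on $N\otimes M_t^{-1}$. The Hodge star
is an antilinear isomorphism from $L\otimes\bar K$ to $K\otimes L^{-1}$
which takes $A^*$ to $\bar\partial$, up to a constant factor. Since
$\bar Q^{-1}\cong Q$ as smooth bundles, we get
\be
[G]=-I(L)-\overline{I(K\otimes L^{-1})}
+(h^0+n)[Q^{-1}]+(h^1+n)[Q].
\label{4.8}
\ee

By the index theorem for families (\cite{AS}), $I(N)$ has rank
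$\deg N-\gamma+1-g$ and degree
$$
\frac12\int_{C\times X}c_1({\cal M})^2-(\deg N+1-g)\deg{\cal M}_x.
$$
Hence the ranks of $I(L)$ and $I(K\otimes L^{-1})$ add up to $-2\gamma$.
By (\ref{4.2}) their degrees are equal, and complex conjugation reverses
the sign of the degree. So (\ref{4.8}) and (\ref{4.4}) give
\be
\mbox{rank}\ G=2n+h^0+h^1+2\gamma, \qquad
\deg G=(h^1-h^0)\deg V\neq 0.
\label{4.9}
\ee

4) {\it A trivial subbundle.}
For $(u',v')\in E$ consider the linear functional on the target of $T_t$
which ignores the finite-dimensional components and is given by
$$
\ell_t(a,b)=\langle s_ta,v'\rangle+\langle\bar s_tb,u'\rangle,
$$
where the brackets denote the $L^2$-products. By (\ref{4.7}) and
(\ref{2.3}), on the image of $T_t$ it equals
$$
\langle Au-\lambda v,v'\rangle+\langle A^*v-\lambda u,u'\rangle=
\langle u,A^*v'-\lambda u'\rangle+\langle v,Au'-\lambda v'\rangle=0.
$$
So $\ell_t$ is a functional on $G_t$. It is continuous in $t$ and antilinear
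in $(u',v')$. It is nonzero for $(u',v')\neq 0$, because $s_t$ has only
finitely many zeros on $X$. Thus $G^*$ contains a trivial subbundle of
rank $m$.

By (\ref{4.9}) the bundle $G^*$ is not trivial. Therefore
$$
m\leq\mbox{rank}\ G-1=2n+h^0+h^1+g+2.
$$
Theorem 2 is proved.

\bc
{\bf \S 5. The Laplace, Dirac, and Pauli operators}
\ec

We now go through the three examples of \S 2.

For the trivial bundle we have $h^0=1$ and $h^1=g$. The complex multiplicity
of an eigenvalue of $A^*A$ equals the multiplicity of the corresponding
eigenvalue of the Laplacian on real functions. The $k$-th positive
eigenvalue has $n\leq k-1$. Theorems 1 and 2 therefore give

{\bf Theorem 3.}
{\sl For every smooth metric on a closed connected oriented surface of
genus $g$, whose conformal class has gonality $\gamma$, and for every
$k\geq 1$,
\be
m_k\leq 2k+g+2\gamma-1.
\label{5.1}
\ee
If $g\neq 1$, then also}
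\be
m_k\leq 2k+2g+1.
\label{5.2}
\ee

For $g\geq 2$ the bound (\ref{5.2}) is lower than (\ref{1.2}) by $2g-2$.
For $k=1$ it coincides with (\ref{1.3}), and (\ref{5.1}) improves on
(\ref{1.3}) whenever $2\gamma<g+2$. For $g=0$ and $g=1$ we recover, without
using nodal sets, the bounds $2k+1$ and $2k+4$.

Next let $L$ be a spin structure. The eigenspaces of the Dirac operator are
quaternionic vector spaces. As in \cite{FLPP} and \cite{KMP}, we list the
positive eigenvalues $\Lambda_1\leq\Lambda_2\leq\dots$ according to their
quaternionic multiplicities, and we denote by $\mu_k$ the quaternionic
multiplicity of $\Lambda_k$. Then $m=2\mu_k$ and $n\leq 2(k-1)$.
By Serre duality $h^0=h^1$. This common value $h$ is the quaternionic
dimension of the space of harmonic spinors, and $h\leq[(g+1)/2]$ by
Clifford's theorem (see \cite{H}). From Theorem 1, Proposition 4, and
(\ref{3.4}) we obtain

{\bf Theorem 4.}
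{\sl For every smooth metric and every spin structure on a closed connected
oriented surface of genus $g$, and for every $k\geq 1$,
\be
\mu_k\leq 2k-2+h+\gamma\leq 2k+g.
\label{5.3}
\ee
A nonzero eigenspinor with eigenvalue $\Lambda_k$ has at most
$4k-4+2h+g$ zeros.}

Bounds on zeros in terms of $k$ and $g$ were known for the special metrics
which minimise an eigenvalue in a conformal class (\cite{A}, \cite{M}).
For a boundary problem on planar domains, simplicity and nonvanishing of the
first eigenspinor are treated by other means in \cite{AQ}.

On the sphere $h=0$ and $\gamma=1$. So for every metric $\Lambda_1$ is
simple and its eigenspinors have no zeros. By Example 2 of \S 2, they
define an unbranched immersion of the sphere with the positive potential
$\Lambda_1e^{\alpha}/2$.

Finally, consider a magnetic field of flux $2\pi p$. If one of $h^0$ and
$h^1$ vanishes, then $h^0+h^1=|p|$. Otherwise Clifford's theorem, applied to
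$L$ and to $K\otimes L^{-1}$, gives $h^0+h^1\leq g+1$. Hence Theorem 1
implies

{\bf Proposition 5.}
{\sl For any metric and any smooth magnetic field of flux $2\pi p$, the
$k$-th positive eigenvalue of the magnetic Dirac operator, counted over
${\bf C}$, has complex multiplicity at most
$$
2k+g+1+\max\{|p|,\,g+1\}.
$$
On the sphere this multiplicity is at most $2k+|p|$.}

The corresponding eigenvalue of the Pauli operator has twice this
multiplicity.

{\bf Examples.}

1) The round sphere, with $L$ of degree $j\geq -1$ and an $SU(2)$-invariant
Hermitian metric. The sections of $L$ split into irreducible representations
of dimensions $j+1,\ j+3,\ j+5,\dots$, and the first summand is $H^0(X,L)$.
So the first positive eigenvalue has $m\geq j+3$, and equality holds in
(\ref{3.5}).

2) The flat hexagonal torus with the trivial bundle. The dual lattice has
six shortest nonzero vectors. So the first positive eigenvalue has $m=6$,
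and equality holds in (\ref{3.5}). Here $h^0=h^1=1$, and (\ref{4.1}) would
give $m\leq 5$. Thus the hypothesis of Theorem 2 cannot be dropped.

3) A flat rectangular torus, with the spin structure which is antiperiodic
along both sides. Here $h^0=h^1=0$, and the frequencies form a shifted
lattice with four shortest vectors. So $m=4$, and equality holds in
(\ref{3.5}) again.

The bundle of Example 1 with $j=-1$ and the bundles of Examples 2 and 3 are
spin structures. The three nontrivial spin structures on the torus are
permuted by diffeomorphisms. Together with Theorem 4 this gives

{\bf Proposition 6.}
{\sl The maximum of $\mu_1$ over all smooth metrics equals $1$ on the
sphere, $3$ on the torus with the trivial spin structure, and $2$ on the
torus with a nontrivial one.}

\bc
{\bf \S 6. Two problems on multiplicities}
\ec

Theorems 3 and 4 do not determine the true order of growth of the
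multiplicities in $k$ or in $g$. In particular, for $k=1$ and a general
conformal class, Theorem 3 does not go below (\ref{1.3}).

On the round sphere the Dirac eigenvalue $j$ has quaternionic multiplicity
$j$ and first occurs at the place $k=j(j-1)/2+1$. This leads to

{\bf Problem 1.}
{\sl Does every metric on the sphere satisfy $\mu_k(\mu_k-1)\leq 2(k-1)$?}

Theorem 4 gives an affirmative answer for $k=1$. For $k=2$ it leaves open
whether $\mu_2=3$ can occur.

The bounds (\ref{1.2}) and (\ref{1.3}) also hold for Schr\"odinger operators
and have counterparts on nonorientable surfaces. Our argument needs a
complex structure, and it applies to an operator $\Delta+W$, where
$\Delta\geq 0$, only at eigenvalues $\nu>\max W$. For such $\nu$ the
eigenspace coincides with the eigenspace, with eigenvalue $1$, of the
Laplacian of the metric $(\nu-W)e^{2\alpha}|dz|^2$. The number of lower
eigenvalues is the same for the two operators, since in both cases it is the
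Morse index of the form
$$
\int_X\left(|\nabla u|^2-(\nu-W)u^2\right)d\mbox{Area}.
$$
So Theorem 3 carries over to these eigenvalues. If $\nu-W$ changes sign,
the second inequality in (\ref{2.6}) is no longer available.

{\bf Problem 2.}
{\sl Does (\ref{1.4}) hold for all eigenvalues of Schr\"odinger operators,
numbered from $k=0$, and is there an analogous bound on nonorientable
surfaces?}

\end{document}
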